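\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Zeros of Epstein zeta functions]{Zeros of Epstein zeta functions on and off the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Epstein zeta function of almost every positive definite binary quadratic form has a positive proportion of its zeros on the critical line, and a positive proportion off it.
\end{abstract}
\maketitle

The Epstein zeta function $\zeta_Q(s)=\sum_{v\in\Z^2\setminus\{0\}}Q(v)^{-s}$ of a positive definite real binary form has a functional equation of Riemann's type, but usually no Euler product. It is the standard test of how much of the Riemann hypothesis survives without one. Let $N(T)$ count its zeros with $0<\Im s\le T$, and let $N_0(T)$ count those with $\Re s=\frac12$. The argument principle gives $N(T)\sim\pi^{-1}T\log T$.

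The study of $N_0(T)$ began with Potter--Titchmarsh \cite{PT}, who showed that it is unbounded. Their bound for the gaps between critical zeros, improved in \cite{Sa,JS}, gives lower bounds $T^c$ with $c<1$. Much more is known for rational forms, because $\zeta_Q$ is then a combination of Hecke $L$-functions. There may be zeros off the line \cite{DH}, but Rezvyakova \cite{Re} proved by Selberg's method that a positive proportion lie on it. Bombieri--Hejhal \cite{BH} proved that $N_0(T)\sim N(T)$, assuming the generalised Riemann hypothesis and a spacing hypothesis.

In this paper we consider irrational forms, for which those Euler products are not available. As far as we know, it has not been decided for any such form whether a positive proportion of the zeros lie on the line, or whether almost all of them do. We answer both questions for the forms that we call \emph{Diophantine} (Definition \ref{dioph}). They include almost every form, as well as $m^2+\pi n^2$ and $m^2+en^2$. Our main result is the following.

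\begin{thm}\label{main}
Let $Q(m,n)=m^2+\alpha mn+\beta n^2$ be positive definite.
\begin{itemize}
\item[(a)] If $Q$ is Diophantine, or if $\alpha,\beta$ are algebraic and not both rational, then $\liminf_{T\to\infty}N_0(T)/N(T)>0$.
\item[(b)] If $Q$ is Diophantine, then $\limsup_{T\to\infty}N_0(T)/N(T)<1$.
\end{itemize}
\end{thm}

Part (b) comes from a limit law for the zeros near the line. Since $\zeta_Q$ is essentially the Eisenstein series $E(z,s)$ of the modular surface at a fixed point $z$, this law makes sense on any surface with a cusp.

\begin{thm}\label{law}
Let $\eta=\eta(T)>0$ satisfy $\eta\to0$ and $\eta\log T\to\infty$, and let $t$ be uniformly distributed in $[T,2T]$. Let $\rho$ run over the zeros with $\Re\rho>\frac12$ of one of the following functions:
\begin{itemize}
\item[(i)] $s\mapsto E(z,s)$, on any hyperbolic surface of finite area with a cusp, where $z$ is independent of $t$ and has an absolutely continuous law;
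\item[(ii)] $\zeta_Q$, for a fixed Diophantine form $Q$.
\end{itemize}
Then, as $T\to\infty$, the points $w=(\rho-\frac12-it)/\eta$ converge in law to the determinantal process on $\{\Re w>0\}$ with kernel $\pi^{-1}(w+\overline{w'})^{-2}$.
\end{thm}

A few comments are in order. Together with \cite{Re}, part (a) covers every form with algebraic coefficients. Part (b) shows that the conclusion of Bombieri and Hejhal is false for almost every real form. We do not determine the exact proportion, we do not prove (b) for algebraic forms, and we say nothing about forms of Liouville type.

The limit in Theorem \ref{law} is the zero set studied by Peres--Vir\'ag \cite{PV}. The underlying Gaussian function is known to be a limit of Dirichlet series with independent random coefficients \cite{BDIM}. Independence of the values of a generic form was used in \cite{SS} to study zeros in the half-plane of absolute convergence.

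For Theorem \ref{law}(i) we adapt one step of Studnia's proof of quantum ergodicity for pseudo-Laplacians \cite{St}. He treats an eigenfunction whose zero mode has been cut off at a horocycle as a solution of the Helmholtz equation with a source on that horocycle, and he bounds the source by Bessel's inequality. We move the cut down to height $T^{-o(1)}$, where the horocycle winds through the whole surface. Our overall argument has three steps.\\
1) What is cut off is now a short Dirichlet polynomial, and the bound on the source shows that the rest is negligible slightly to the right of the line. Dyatlov \cite{Dy} and Bonthonneau \cite{Bo} used related resolvent estimates further from the line.\\
2) The frequencies of this polynomial are quantitatively independent, so it is asymptotically Gaussian. This gives Theorem \ref{law}, and then part (b).\\
3) On the line, a short polynomial no longer approximates $\zeta_Q$, but it still carries a fixed share of the mean square. Testing against it, as in \cite{RS}, shows that the first and second moments are comparable. The method of Hardy--Littlewood \cite{HL} then gives (a) without a mollifier.

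The estimate of step 1 holds only on average over $z$. For a single form, and in step 3, we replace that average by a counting theorem of Eskin--Margulis--Mozes \cite{EMM}. Counting results of this kind were applied to mean squares of Eisenstein series in \cite{KKL,BaHo}. We prove the mean square bounds here, since we need the exact power of $\log T$ and a version for short integrals.

\section{Preliminaries}

\subsection{Notations}\label{nota}
We put $L=\log T$, and $\E$ denotes the average over $t\in[T,2T]$. The parameter $\eta$ is as in Theorem \ref{law}, and $T$ may be restricted to any sequence tending to infinity. We set $A=(\eta L)^{1/2}$, so that
\[A\to\infty,\qquad e^{(A+1)/\eta}=T^{o(1)}.\]
We fix a smooth function $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The variable $w$ stays in a compact subset of $\{\Re w>0\}$. Implied constants may depend on this subset, on the form and on the surface.

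Let $P$ be a nonzero real polynomial of degree at most $k$, and let $\|P\|$ be the largest modulus of its coefficients. By the Remez inequality \cite{BG}, for every bounded set $U$,
\begin{equation}\label{remez}
\operatorname{meas}\{x\in U:\ |P(x)|\le\eps\|P\|\}\ll_{U,k}\eps^{1/k}.
\end{equation}

\subsection{Eisenstein series and the pseudo-Laplacian}
Let $X=\Gamma\backslash\mathbb H$ have finite area $|X|$, and let the stabiliser $\Gamma_\infty$ of $\infty$ be generated by $z\mapsto z+1$. A coset $\Gamma_\infty\gamma$ is described by the bottom row $v=\pm(c,d)$ of $\gamma$. We write
\[\mu_v(z)=\frac1{\Im\gamma z}=\frac{|cz+d|^2}{y},\qquad E(z,s)=\sum_v\mu_v(z)^{-s}.\]
By Shimizu's lemma, $|\det(v,v')|\ge1$ for distinct cosets. Hence $|c|\ge1$ for every nontrivial coset, and $O(B^2)$ cosets have $|v|\le B$.

We use the following facts from \cite{Iw}. In $\Re s\ge\frac12$, the function $E(z,s)$ has finitely many poles $s_j$, all simple and in $(\frac12,1]$. The residue at $1$ is $1/|X|$. The zero mode of $E$ is $y^s+\varphi(s)y^{1-s}$ at $\infty$, and a multiple of $y^{1-s}$ at any other cusp. The function $\varphi$ is bounded for $\frac12\le\Re s\le2$, $|\Im s|\ge1$, and $|\varphi|\le1$ on the critical line.

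Let $\Delta$ be the nonnegative Laplacian. The pseudo-Laplacian \cite{CdV} acts on functions whose zero mode vanishes above a given horocycle. Its non-cuspidal eigenfunctions are Eisenstein series with the zero mode removed above that horocycle, and $\Delta-s(1-s)$ maps them to measures on it \cite[Section 2]{St}. Section \ref{horo} uses a smoothed version of this identity.

\subsection{Review of Epstein zeta functions}
If $Q(m,n)=|m+nz|^2$, then $\zeta_Q(s)=2\zeta(2s)y^{-s}E(z,s)$ for $\Gamma=\mathrm{PSL}_2(\Z)$. We put
\[F(s)=\zeta_Q(s)/\zeta(2s)=\sum_{v\text{ primitive}}Q(v)^{-s}.\]
In $\Re s\ge\frac12$, this function has polynomial growth, and its only pole is a simple one at $s=1$. In $\Re s>\frac12$ it has the same zeros as $\zeta_Q$.

Let $q=\sqrt{4\beta-\alpha^2}/2\pi$. The function $q^s\Gamma(s)\zeta_Q(s)$ is invariant under $s\mapsto1-s$. For $s=\frac12+it$, let $\vartheta(t)=\arg(q^s\Gamma(s))$. Then $\vartheta'(t)=\log(qt)+O(1/t)$, and $Z(t)=e^{i\vartheta(t)}\zeta_Q(s)$ is real. The usual contour shift \cite[Section 5.2]{IK} gives
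\begin{equation}\label{afe}
Z(t)=2\Re\Big(e^{i\vartheta(t)}\sum_{v\ne0}Q(v)^{-1/2-it}V_t(Q(v))\Big)+O(e^{-t}),
\end{equation}
where
\[V_t(\mu)=\frac1{2\pi i}\int_{(2)}\frac{\Gamma(s+\xi)}{\Gamma(s)}\Big(\frac q\mu\Big)^\xi e^{\xi^2}\frac{d\xi}\xi.\]
Moving the line to $\Re\xi=-\frac14$ or to $\Re\xi=3$ and using Stirling's formula, we have
\begin{equation}\label{V}
|V_t(\mu)|+t|\partial_tV_t(\mu)|\ll(1+\mu/t)^{-3}.
\end{equation}

\begin{defi}\label{dioph}
The form $Q$ is Diophantine if for every $k$ there is $C$ such that $|P(\alpha,\beta)|\ge H^{-C}$ for all $H\ge2$ and all nonzero integer polynomials $P$ of degree at most $k$ with $\|P\|\le H$. It is also called Diophantine if $\alpha=0$ and the same holds for polynomials in $\beta$ alone.
\end{defi}

Almost every form is Diophantine, by \eqref{remez} and the Borel--Cantelli lemma. Mahler's transcendence measures \cite{Ma} give the examples $\beta=\pi$ and $\beta=e$.

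From now on, $Q$ satisfies the hypothesis of Theorem \ref{main}(a). Then one of $\alpha,\beta$ is irrational, and for integer polynomials of bounded degree with $\|P\|\le H$,
\begin{equation}\label{liou}
P(\alpha,\beta)=0\quad\text{or}\quad|P(\alpha,\beta)|\ge H^{-C}.
\end{equation}
In the algebraic case this is Liouville's inequality.

The theorem of Eskin, Margulis and Mozes \cite[Theorem 1.3 and Lemma 10.3]{EMM} concerns an irrational form $\tilde Q$ of signature $(2,2)$. Assume that, for some $C$, we have $\|\tilde Q-Q'/k\|>k^{-C}$ for all integral forms $Q'$ and all real $k\ge2$. Then $\tilde Q$ has at most four rational isotropic planes. Moreover, the number of $x\in\Z^4$ outside these planes with $|x|\le B$ and $|\tilde Q(x)|<1$ is asymptotic to a constant times $B^2$.

We apply this to $\tilde Q(v,v')=Q(v)-Q(v')$. Let $\omega\in\{\alpha,\beta\}$ be irrational. An approximation $\|\tilde Q-Q'/k\|\le k^{-C}$ would give integers $a\ne0$ and $b$, of size $O(k)$, with $|a\omega-b|\ll k^{1-C}$. For large $C$ this contradicts \eqref{liou}. Each isotropic plane contains $O(B^2)$ of the points, so for $M\ge1$,
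\begin{equation}\label{pairs}
\#\{(v,v'):\ Q(v),Q(v')\le M,\ |Q(v)-Q(v')|<1\}\ll M.
\end{equation}

\section{Estimates on a low horocycle}\label{horo}

In this section we carry out step 1 on an arbitrary surface. The part that we cut off is
\[S(z,s)=\sum_v\chi(\eta\log\mu_v(z)-A)\,\mu_v(z)^{-s}.\]

\begin{prop}\label{trunc}
For $s=\frac12+it+\eta w$ with $t\in[T,2T]$,
\[\eta\,\|E(\cdot,s)-S(\cdot,s)\|_{L^2(X)}^2\ll e^{-2A\Re w}+T^{-1}.\]
\end{prop}

The source will be of the form $E_g(z)=\sum_vg(1/\mu_v(z))$ with $g\in C_c^\infty(0,\infty)$. We first record the Bessel inequality that controls it. Put $\hat g(s)=\int_0^\infty g(y)y^{-s-1}dy$.

\begin{lem}\label{bessel}
We have $\|E_g\|^2\le2\int_0^\infty|g|^2y^{-2}dy+C\sum_j|\hat g(s_j)|^2$.
\end{lem}

\begin{proof}
Mellin inversion and unfolding give
\[\|E_g\|^2=\int_0^\infty|g|^2\frac{dy}{y^2}+\frac1{2\pi i}\int_{(2)}\varphi(s)\hat g(s)\overline{\hat g(\bar s)}\,ds.\]
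Move the line to $\Re s=\frac12$. The residues are $O(|\hat g(s_j)|^2)$. Since $|\varphi|\le1$ on the new line, Cauchy--Schwarz and Plancherel bound the new integral by $\int|g|^2y^{-2}dy$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trunc}]
High in the cusp $\infty$ we have $S=y^s$, and high in the other cusps $S=0$. Since $\Re s>\frac12$, the function $R=E-S$ is in $L^2(X)$.

On functions of $r=\log y$, the Laplacian is $-\partial_r^2+\partial_r$. With $\theta(r)=\chi(-\eta r-A)$, we obtain
\[(\Delta-s(1-s))R=E_g,\qquad g(e^r)=\big(\theta''(r)+(2s-1)\theta'(r)\big)e^{sr}.\]
The function $g(e^r)$ is supported in $A\le-\eta r\le A+1$, where it is $O(\eta Te^{r\Re s})$. Therefore
\[\int_0^\infty|g|^2y^{-2}dy\ll\eta^2T^2\int_{-\infty}^{-A/\eta}e^{2\eta r\Re w}dr\ll\eta T^2e^{-2A\Re w}.\]
On this support $e^{|r|}\le T^{o(1)}$, and $|s-s_j|\gg T$. Repeated integration by parts in $r$ thus gives $\hat g(s_j)\ll T^{-1}$.

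Both $R$ and $\Delta R$ are in $L^2$, so $R$ is in the domain of the self-adjoint operator $\Delta$. Hence
\[\|R\|\le\frac{\|E_g\|}{|\Im s(1-s)|}\ll\frac{\|E_g\|}{\eta T}.\]
Lemma \ref{bessel} now gives the claim.
\end{proof}

\section{Mean square bounds for a fixed form}

We now prove an analogue of Proposition \ref{trunc} without an average over $z$, along with the estimates needed in step 3.

\subsection{Bounds on the critical line}

\begin{lem}\label{mean}
Suppose that $|W_t(\mu)|+T|\partial_tW_t(\mu)|\le\omega_j$ for $t\in[T,2T]$ and $2^j\le\mu<2^{j+1}$. Suppose also that $\sum_j2^{j/2}\omega_j<\infty$. Then
\[\E\Big|\sum_{v\ne0}Q(v)^{-1/2-it}W_t(Q(v))\Big|^2\ll\sum_j(1+2^j/T)\,\omega_j^2,\]
where $j$ runs over the integers with $2^{j+1}>\min_{v\ne0}Q(v)$.
\end{lem}

\begin{proof}
Write $W_t=W_T+\int_T^t\partial_\tau W_\tau\,d\tau$. By Minkowski's inequality, we may assume that $W$ does not depend on $t$. Put $b_v=Q(v)^{-1/2}W(Q(v))$. Majorise the indicator of $[1,2]$ by a nonnegative function whose Fourier transform is supported in $[-1,1]$. The mean square is then
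\[\ll\sum_{|\log(Q(v)/Q(v'))|\le1/T}|b_vb_{v'}|\le\sum_v|b_v|^2n(v),\]
where $n(v)$ is the number of $v'$ that occur with $v$.

Let $r_k$ be the number of $v$ with $k\le Q(v)<k+1$. By \eqref{pairs}, $\sum_{k\le M}r_k^2\ll M$. Cauchy--Schwarz then shows that the sum of $n(v)$ over $2^j\le Q(v)<2^{j+1}$ is $O(2^j(1+2^j/T))$. For these $v$ we have $|b_v|^2\le2^{-j}\omega_j^2$, and the lemma follows.
\end{proof}

\begin{prop}\label{second}
We have $\E Z(t)^2\ll L$. Moreover, for $1/L\le h\le1$,
\[\E\Big|\int_0^hZ(t+u)\,du\Big|^2\ll h.\]
\end{prop}

\begin{proof}
The first bound follows from \eqref{afe}, \eqref{V} and Lemma \ref{mean}, with $\omega_j\ll(1+2^j/T)^{-3}$.

For the second, apply \eqref{afe} at $t+u$. Replace $\vartheta(t+u)$ by $\vartheta(t)+u\log(qt)$, and $V_{t+u}$ by $V_t$. The total error is
\[\ll T^{-1}\sum_{v\ne0}Q(v)^{-1/2}(1+Q(v)/T)^{-3}\ll T^{-1/2}.\]
The integral is therefore given by the right side of \eqref{afe}, up to this error, with $V_t$ replaced by
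\[W_t(\mu)=V_t(\mu)\,k(\log(qt/\mu)),\qquad k(x)=\int_0^he^{iux}du.\]
Since $|k(x)|+|k'(x)|\ll h/(1+h|x|)$, we may take
\[\omega_j\ll\frac h{1+h|L-j\log2|}\,(1+2^j/T)^{-3}.\]
Then $\sum_j(1+2^j/T)\omega_j^2\ll h$.
\end{proof}

\subsection{Approximation by the short sum}
Define
\[S_Q(s)=\sum_{v\text{ primitive}}\chi(\eta\log Q(v)-A)\,Q(v)^{-s}.\]

\begin{cor}\label{truncQ}
For $s=\frac12+it+\eta w$, we have
\[\sqrt\eta\;\E|F(s)-S_Q(s)|\ll Ae^{-A\Re w}+T^{-1}.\]
\end{cor}

\begin{proof}
It is known that $\int_0^Y|\zeta(1+2i\tau)|^{-2}d\tau\ll Y$, see \cite{BIR}. With Proposition \ref{second} and Cauchy--Schwarz, this gives
\begin{equation}\label{L1}
\int_{-Y}^Y|F(\tfrac12+i\tau)|\,d\tau\ll Y\sqrt{\log Y}\qquad(Y\ge2).
\end{equation}
Let $\psi(\xi)=-\int_0^1\chi'(x)e^{\xi x}dx$. This function is entire, $\psi(0)=1$, and $\psi(\xi)\ll_ke^{\max(\Re\xi,0)}(1+|\xi|)^{-k}$ for every $k$. Laplace inversion gives
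\[S_Q(s)=\frac1{2\pi i}\int_{(1/\eta)}F(s+\eta\xi)\,e^{A\xi}\psi(\xi)\frac{d\xi}\xi.\]
Move the line to $\Re\xi=-\Re w$, where $\Re(s+\eta\xi)=\frac12$. The residue at $\xi=0$ is $F(s)$. The residue at $\xi=(1-s)/\eta$ is $O(T^{-1})$, because there $|\xi|\gg T$ and $e^{(A+1)\Re\xi}\le T^{o(1)}$. Hence
\[|F(s)-S_Q(s)|\ll e^{-A\Re w}\int_\R\frac{|F(\frac12+i\Im s+i\eta\tau)|}{(1+|\tau|)^3}\,d\tau+T^{-1}.\]
By \eqref{L1}, the last integral has mean $O(\sqrt L)$. Finally, $\sqrt{\eta L}=A$.
\end{proof}

\section{Gaussian limit of the short sums}

This section deals with step 2. Its main result is Proposition \ref{gauss}.

\subsection{Independence of the frequencies}

\begin{defi}
A family of positive numbers is independent if for every $k$ there is $C$ with the following property. For all $M\ge2$, all distinct members $\mu_i\le M$, and all integers $n_i$ with $0<\sum|n_i|\le k$,
\[\Big|\sum n_i\log\mu_i\Big|\ge M^{-C}.\]
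\end{defi}

\begin{lem}\label{indQ}
If $Q$ is Diophantine, then the set $\mathcal M$ of values $Q(m,n)$ with $\gcd(m,n)=1$ and $mn\ne0$ is independent. Each of them is taken by exactly $r$ primitive vectors, where $r=4$ if $\alpha=0$ and $r=2$ otherwise.
\end{lem}

\begin{proof}
View $Q(m,n)$ as a polynomial of degree one in $(\alpha,\beta)$, or in $\beta$ if $\alpha=0$. Two primitive vectors give proportional polynomials only if they agree up to sign, or up to the signs of both coordinates if $\alpha=0$. By Definition \ref{dioph}, different polynomials have different values, which gives the multiplicity.

By unique factorisation, $\prod_{n_i>0}\mu_i^{n_i}-\prod_{n_i<0}\mu_i^{-n_i}$ is the value of a nonzero integer polynomial of degree at most $k$, with coefficients $O(M^k)$. Apply Definition \ref{dioph} to it, and note that both products are at most $M^k$.
\end{proof}

\begin{lem}\label{indz}
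On any surface $X$, for almost every $z$, the family $(\mu_v(z))$ indexed by the nontrivial cosets is independent.
\end{lem}

\begin{proof}
Fix $k$, and let $z$ range over a compact set, so that $\mu_v\asymp|v|^2$. Take distinct nontrivial cosets $v_i=(c_i,d_i)$ with $|v_i|\le B$, and integers $n_i\ne0$ with $\sum|n_i|\le k$. We may assume that $n_1>0$. Then $\Lambda=\sum n_i\log\mu_{v_i}$ equals $\log(P_+/P_-)$, where
\[P_\pm=y^{k_\mp}\prod_{\pm n_i>0}|c_iz+d_i|^{2|n_i|},\qquad k_\pm=\sum_{\pm n_i>0}|n_i|.\]
These are polynomials of degree at most $2k$.

Treat $z$ and $\bar z$ as independent variables, and substitute $-d_1/c_1$ for $z$ and $i$ for $\bar z$. Then $P_+=0$. By Shimizu's lemma, $|c_jz+d_j|\ge1/B$ for $j\ne1$, and so $|P_-|\ge(2B)^{-k}$. Since $|d_1/c_1|\le B$, it follows that $\|P_+-P_-\|\gg B^{-3k}$.

If $|\Lambda|\le\eps\le1$, then $|P_+-P_-|\ll\eps B^{2k}$. By \eqref{remez}, this happens on a set of area $O((\eps B^{5k})^{1/(2k)})$. Take $\eps=B^{-4k^2-7k}$ and sum over the $O(B^{2k})$ choices of $(v_i,n_i)$. The exceptional set has area $O(1/B)$. The Borel--Cantelli lemma along powers of $2$ gives the required bound for almost every $z$ and all large $B$. This implies that no $\Lambda$ vanishes at $z$, so small $B$ are covered by increasing $C$.
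\end{proof}

\subsection{The limit function}
Let $\xi_n$ be independent standard complex Gaussian variables, and put
\[\mathcal G(w)=\frac{\sqrt2}{w+1}\sum_{n\ge0}\xi_n\Big(\frac{w-1}{w+1}\Big)^n\qquad(\Re w>0).\]
Its covariance is $1/(w+\overline{w'})$. Peres and Vir\'ag \cite{PV} proved that the zeros of $\sum\xi_nx^n$ in the unit disc form a determinantal process with kernel $\pi^{-1}(1-x\overline{x'})^{-2}$. By conformal invariance of the Bergman kernel, the zeros of $\mathcal G$ form the process in Theorem \ref{law}.

\begin{prop}\label{gauss}
Let $(\mu)$ be an independent family. Assume that $\sum\mu^{-s}$ converges for $\Re s>1$ and extends near $s=1$ with a simple pole of residue $\kappa>0$. Then
\[Y(w)=\sqrt{\eta/\kappa}\,\sum_\mu\chi(\eta\log\mu-A)\,\mu^{-1/2-it-\eta w}\]
converges in law to $\mathcal G$, for the topology of locally uniform convergence.
\end{prop}

\begin{proof}
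Write $Y(w)=\sum a_\mu(w)\mu^{-it}$. We have $\sup_\mu|a_\mu(w)|\ll\sqrt\eta$. We also have
\[\sum_\mu a_\mu(w)\overline{a_\mu(w')}=\frac\eta\kappa\sum_\mu\mu^{-1-\eta(w+\overline{w'})}+o(1)=\frac1{w+\overline{w'}}+o(1).\]
Indeed, with $b=\min(\Re w,\Re w')$, removing the cutoff costs $O(e^{-Ab}\eta\sum\mu^{-1-\eta b})=O(e^{-Ab})$.

Now expand a moment $\E\,Y(w_1)\cdots Y(w_k)\overline{Y(w'_1)\cdots Y(w'_l)}$. Every $\mu$ that occurs is at most $T^{o(1)}$, so there are $T^{o(1)}$ terms. If the two lists of frequencies are not permutations of each other, independence bounds the mean of the term by $T^{-1+o(1)}$. The other terms have $k=l$. Among them, those with a repeated frequency in the first list contribute $O(\eta)$. The moment therefore tends to $0$ if $k\ne l$, and otherwise to
\[\sum_{\sigma\in\mathfrak S_k}\prod_{i=1}^k\frac1{w_i+\overline{w'_{\sigma(i)}}}.\]
These are the moments of $\mathcal G$, so the finite-dimensional laws converge. The case $k=l=1$ bounds $\E|Y(w)|^2$ locally uniformly. Cauchy's formula and Montel's theorem then give tightness.
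\end{proof}

\section{Analysis on the critical line}

To find sign changes of $Z$, we must know that the mean square in Proposition \ref{second} does not come from rare large values. We shall prove the following.

\begin{prop}\label{first}
We have $\E|Z(t)|\gg\sqrt L$.
\end{prop}

We first select vectors whose values satisfy few multiplicative relations. In the algebraic case we use large prime factors, as Cassels \cite{Ca} did for the Hurwitz zeta function.

\begin{lem}\label{select}
There is a set $\mathcal V$ of primitive vectors with the following properties.
\begin{itemize}
\item[(1)] For large $M$, $\sum_{v\in\mathcal V,\,Q(v)\le M}1/Q(v)\gg\log M$.
\item[(2)] Let $v_1,v_2\in\mathcal V$ with $Q(v_2)\le Q(v_1)$. Then $O(1)$ pairs $v_3,v_4\in\mathcal V$ satisfy both $Q(v_3),Q(v_4)\le Q(v_1)$ and $Q(v_3)Q(v_4)=Q(v_1)Q(v_2)$.
\end{itemize}
\end{lem}

\begin{proof}
If $Q$ is Diophantine, take all primitive vectors with $mn\ne0$ and apply Lemma \ref{indQ}.

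Otherwise $Q(m,n)=(m+zn)(m+\bar zn)$, where $z$ is algebraic of degree at least $3$. Let $f(m,n)=a\prod(m+z_in)$ be the irreducible integral form built from the conjugates $z_i$ of $z$, among which is $\bar z$. Let $\mathcal V$ be the set of primitive $v$ such that $f(v)$ has a prime factor $p\ge|v|^2$ not dividing $a$. Proposition \ref{cheb} in the appendix gives (1).

Let $v=(m,n)\in\mathcal V$, with prime $p$. The $z_i$ are integral at the primes above $p$ of the splitting field, and one of these primes divides some $m+z_in$. After applying a Galois automorphism, we find such a prime $\mathfrak p_v$ dividing $m+zn$, and hence $Q(v)$. Suppose that $v'$ is primitive, $Q(v')\le Q(v)$, and $\mathfrak p_v$ divides $Q(v')$. Then $p\mid f(v')$ and $|v'|^2\ll p$. By \eqref{lattice} there are $O(1)$ such $v'$. In particular, each value of $Q$ is taken $O(1)$ times on $\mathcal V$.

In the equation of (2), $\mathfrak p_{v_1}$ divides $Q(v_3)$ or $Q(v_4)$. So one of these two vectors has $O(1)$ possibilities, and the value of $Q$ at the other is then determined.
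\end{proof}

\begin{proof}[Proof of Proposition \ref{first}]
Fix a small $\delta>0$, depending on the exponent in \eqref{liou} for degree two, and put
\[D(t)=\sum_{v\in\mathcal V,\ Q(v)\le T^\delta}Q(v)^{-1/2-it}.\]

We first bound its fourth moment. By \eqref{liou}, two unequal products $Q(v_1)Q(v_2)$ and $Q(v_3)Q(v_4)$ have logarithms differing by at least $T^{-O(\delta)}$. These terms contribute $O(T^{-1+O(\delta)})$. For equal products, we may assume by symmetry that $Q(v_1)$ is the largest of the four values. Lemma \ref{select}(2) then gives
\begin{equation}\label{D4}
\E|D|^4\ll\Big(\sum_{0<Q(v)\le T^\delta}\frac1{Q(v)}\Big)^2\ll L^2.
\end{equation}

Next we correlate $D$ with $\zeta_Q$. Let $\mu\le T^\delta$ be a value of $Q$, and let $T_1\in[\frac54T,\frac74T]$. In the integral below, move to the line $\Re s=2$ and integrate term by term. The pole contributes $O(e^{-T})$, and we get
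\begin{multline*}
\int_\R\zeta_Q(\tfrac12+it)\,\mu^{it}e^{-(t-T_1)^2/T}dt\\
=\sqrt{\pi T}\sum_{v\ne0}Q(v)^{-1/2}\Big(\frac\mu{Q(v)}\Big)^{iT_1}e^{-T\log^2(\mu/Q(v))/4}+O(e^{-T}).
\end{multline*}
If $Q(v)\ne\mu$, then $|\log(\mu/Q(v))|\ge T^{-1/4}$ by \eqref{liou}, and these terms total $O(T^{-10})$. The remaining terms are positive and total at least $\sqrt{\pi T/\mu}$. Multiply by $\mu^{-1/2}$ and sum over the terms of $D$. By Lemma \ref{select}(1),
\[\int_\R|Z(t)D(t)|\,e^{-(t-T_1)^2/T}dt\gg\sqrt T\,L.\]
Now integrate over $T_1$. The range $t\notin[T,2T]$ is negligible, so $\E|ZD|\gg L$.

Finally, H\"older's inequality, Proposition \ref{second} and \eqref{D4} give
\[L\ll(\E|Z|)^{1/2}(\E Z^2)^{1/4}(\E|D|^4)^{1/4}\ll(\E|Z|)^{1/2}L^{3/4},\]
which is the claim.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{law}]
In case (i), put $s=\frac12+it+\eta w$. For almost every $z$, Lemma \ref{indz} and Proposition \ref{gauss} show that $\sqrt{\eta|X|}\,S(z,s)$ converges in law to $\mathcal G$. Here the trivial coset contributes only $O(\sqrt\eta)$.

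By Proposition \ref{trunc} and Cauchy's formula, $\sqrt\eta\,(E-S)$ tends to $0$ in probability, locally uniformly in $w$, when $z$ is distributed according to area. The same then holds for every absolutely continuous law. Hence $\sqrt{\eta|X|}\,E(z,s)$ converges in law to $\mathcal G$.

In case (ii), Lemma \ref{indQ} gives $F(s)=2+2\beta^{-s}+r\sum_{\mu\in\mathcal M}\mu^{-s}$. We argue in the same way, with Corollary \ref{truncQ} in place of Proposition \ref{trunc}. A constant multiple of $\sqrt\eta\,F(\frac12+it+\eta w)$ thus converges in law to $\mathcal G$.

Almost surely $\mathcal G$ is not identically zero. By Hurwitz's theorem, the zeros converge in law in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with (b). Let $p>0$ be the probability that $\mathcal G$ vanishes somewhere in the disc $|w-2|<1$. Let $p(T,K)$ be the probability that $\zeta_Q(\frac12+it+Kw/L)$ vanishes in that disc.

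There is an integer $K\ge1$ such that $p(T,K)\ge p/2$ for all large $T$. Otherwise we could choose $T_K\ge e^{K^2}$, increasing with $K$, such that $p(T_K,K)<p/2$. Along this sequence $\eta=K/\log T_K$ satisfies the hypotheses of Theorem \ref{law}, which gives $\liminf p(T_K,K)\ge p$, a contradiction.

Fix such a $K$. A given zero is detected only by $t$ in an interval of length $2K/L$. So there are at least $pTL/(4K)$ zeros with $\Re\rho>\frac12$ and $T-1\le\Im\rho\le2T+1$. Hence $N(3T)-N_0(3T)\gg T\log T$, which proves (b).

For (a), let $h=K/L$, with a new large constant $K$, and put
\[I(t)=\int_0^h|Z(t+u)|\,du,\qquad J(t)=\Big|\int_0^hZ(t+u)\,du\Big|.\]
By Proposition \ref{second}, $\int_T^{T+1}|Z|\ll\sqrt{TL}$, so the endpoints do not affect Proposition \ref{first}. The two propositions give constants $c,C>0$, independent of $K$, such that for large $T$,
\[\E I\ge ch\sqrt L,\qquad\E I^2\le Ch^2L,\qquad\E J\le C\sqrt h=CK^{-1/2}h\sqrt L.\]
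Choose $K$ so that $\E(I-J)\ge\frac c2h\sqrt L$. Since $0\le I-J\le I$, Cauchy--Schwarz shows that $I>J$ with probability at least $c^2/(4C)$.

For each such $t$, the function $Z$ changes sign in $(t,t+h)$. A given sign change accounts for a set of $t$ of measure at most $h$. Therefore $N_0(2T+1)\gg T/h\gg T\log T$, and (a) follows.
\end{proof}

\appendix
\section{Large prime factors of a binary form}

The following is an instance of Chebyshev's method. See \cite{Gr} for more refined results.

\begin{prop}\label{cheb}
Let $f$ be an irreducible integral binary form of degree $d\ge3$. Let $\mathcal A$ be the set of primitive $v$ with $B/2<|v|\le B$. For large $B$, there are $\gg B^2$ vectors $v\in\mathcal A$ such that $f(v)$ has a prime factor $p\ge B^2$.
\end{prop}

\begin{proof}
For a prime power $\ell$, let $\varrho(\ell)$ be the number of zeros of $f$ in $\mathbb P^1(\Z/\ell\Z)$. Hensel's lemma gives $\varrho(\ell)\ll1$, and Mertens' theorem for number fields gives $\sum_{p\le x}\varrho(p)\log p/p=\log x+O(1)$.

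The primitive $v$ with $\ell\mid f(v)$ lie in $\varrho(\ell)$ lattices of index $\ell$. Two non-proportional vectors of length at most $B$ in such a lattice make an angle of at least $\ell/B^2$. Hence
\begin{equation}\label{lattice}
\#\{v\text{ primitive}:\ |v|\le B,\ \ell\mid f(v)\}\ll1+B^2/\ell.
\end{equation}

We have $\#\mathcal A\asymp B^2$ and $1\le|f(v)|\ll B^d$ on $\mathcal A$. Also $|f(v)|\ge B^d/\log B$ for all but $o(B^2)$ of these vectors. Thus
\[\sum_{v\in\mathcal A}\log|f(v)|=(d+o(1))\,\#\mathcal A\log B.\]
We estimate the contribution of the primes $p<B^2$ to this sum. Fix a small $\eps>0$ and then a large $p_0$. By \eqref{lattice}, the higher powers of these primes contribute $O(B^2)$. The primes $p\le p_0$ contribute $O_{p_0}(B^2)$. The primes $B^{2-\eps}<p<B^2$ contribute $O(\eps B^2\log B+B^2)$.

Now let $p_0<p\le B^{2-\eps}$, and let $u$ be a shortest nonzero vector of one of the $\varrho(p)$ lattices. Discard the vectors divisible by a prime up to $p_0$, by inclusion and exclusion. If $p_0$ is large enough, this shows that the lattice contains at most
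\[(1+\eps)\,\#\mathcal A/p+O_{p_0}(B/|u|)\]
elements of $\mathcal A$. The main terms, weighted by $\log p$, sum to at most $(2+2\eps)\#\mathcal A\log B$. For the errors, note that $|u|\ll B^{1-\eps/2}$ and that $p$ divides the nonzero integer $f(u)$. Their weighted sum is therefore
\[\ll_{p_0}B\sum_{0<|u|\ll B^{1-\eps/2}}\frac{\log|f(u)|}{|u|}\ll B^{2-\eps/2}\log B.\]

For small $\eps$, the primes $p\ge B^2$ must then contribute at least $(d-\frac52)\#\mathcal A\log B$. A single $v$ contributes at most $(d+1)\log B$, and the proposition follows.
\end{proof}

\end{document}
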